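\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}
\newcommand{\tu}{\mathrm{tu}}
\newcommand{\tn}{\mathrm{tn}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\fe}{\mathfrak{e}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fri}{\mathfrak{i}}
\newcommand{\fj}{\mathfrak{j}}
\newcommand{\fk}{\mathfrak{k}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\fm}{\mathfrak{m}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\slp}{sl}
\DeclareMathOperator{\depth}{depth}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\Sp}{Sp}
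\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Sw}{Sw}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{ex}[thm]{Example}
\numberwithin{equation}{section}

\title[Slope preserving property of the local Langlands correspondence]{Slope preserving property of the local Langlands correspondence and an exact orbit method for classical groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For a symplectic, special orthogonal or unitary group over a $p$-adic field with $p$ odd, we identify all ramification slopes of an $L$-parameter with valuations of eigenvalues in the Lie algebra. On the whole topologically unipotent set, the character of an irreducible representation is the Fourier transform of a distribution supported on the elements with the slopes of its parameter. At any level, the Plancherel distribution of the slopes is given by an exact formula on the Lie algebra. The slopes are also the minimum of the types of certain congruence subgroups fixing a vector. The key is a convexity property of subgroups attached to pairs of norms. Preservation of depth is the case of the largest slope.
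\end{abstract}

\maketitle

\section{Introduction}

Let $F$ be a $p$-adic field and $H$ a symplectic, special orthogonal or unitary group over $F$, with defining space $V$ and Lie algebra $\fh$. The local Langlands correspondence (\cite{Art,Mok,MR}) attaches an $L$-parameter $\phi_\pi$ to each irreducible smooth representation $\pi$ of $H$. A basic problem is to relate the ramification of $\phi_\pi$ to the compact open subgroups which fix a vector of $\pi$.

The best known relation compares the Moy--Prasad depth of $\pi$ with the depth of $\phi_\pi$. Ganapathy and Varma \cite{GV} proved one inequality, and Oi proved the other.

\begin{thm}[\cite{GV,Oi}]\label{thm:Oi}
Suppose that $H$ is quasi-split and $p>\dim V+2$. Then the largest depth of a member of the $L$-packet of $\phi$ is $\depth(\phi)$. If $H$ is unitary, then all members have this depth.
\end{thm}

The depth is only the first of a sequence of invariants. If we view $\phi$ as a linear representation, the ramification filtration gives it \textit{slopes}
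\[
\slp(\phi)=(\nu_1\geq\nu_2\geq\cdots\geq0).
\]
The depth is $\nu_1$, and the sum of the slopes is the Swan conductor (up to the factor $2$ for ramified unitary groups). The depth does not determine the conductor, nor even the number of nonzero slopes. Thus Theorem \ref{thm:Oi} leaves open the question which one meets in practice: \textit{given a level subgroup, which slopes occur, and how often?}

We answer this question for every odd $p$. For $Y\in\fh$ with eigenvalues $y_i$ on $V$, let $\slp(Y)$ be the sequence of the numbers $\max\{0,-\val(y_i)\}$, and put $\fh_\nu=\{Y\in\fh\mid\slp(Y)=\nu\}$. We ignore zeros in such sequences, and write $\mu\preceq\nu$ if $\mu_1+\dots+\mu_k\leq\nu_1+\dots+\nu_k$ for all $k$. The Cayley transform $\fc$ maps the set $\fh_\tn$ of topologically nilpotent elements onto the set of topologically unipotent elements of $H$. For a function $f$ on $H$, let $f^\flat$ be $f\circ\fc$ on $\fh_\tn$ and zero elsewhere.

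We also need a supply of subgroups. Let $\alpha$ be an additive norm on $V$ whose dual norm satisfies $\alpha^\#\leq\alpha$, and put
\[
K_\alpha=\{g\in H\mid \alpha^\#(gv-v)>\alpha(v)\text{ for all }v\neq0\}.
\]
The \textit{type} $t(\alpha)$ is the sequence of values of $\alpha-\alpha^\#$ on a basis splitting both norms. The groups of constant type $(r,\dots,r)$ are the Moy--Prasad subgroups $H_{x,r+}$.

Our main theorem is the following.

\begin{thm}[Section \ref{ssec:end}]\label{thm:main}
Let $p$ be odd. Let $\pi$ be an irreducible smooth representation of $H$.
\begin{enumerate}
\item If $\pi^{K_\alpha}\neq0$, then $\slp(\phi_\pi)\preceq t(\alpha)$. Equality holds for some $\alpha$ with $\pi^{K_\alpha}\neq0$.
\item On all of $\fh_\tn$, the character $\Theta_\pi\circ\fc$ is the Fourier transform of an invariant distribution supported on $\fh_{\slp(\phi_\pi)}$. No distribution supported on the complement of $\fh_{\slp(\phi_\pi)}$ has this property.
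\item For every $\nu$ and every $f\in C_c^\infty(H)$, the Plancherel measure $d\sigma$ of $H$ satisfies
\[
\int_{\slp(\phi_\sigma)=\nu}\tr\sigma(f)\,d\sigma=\int_{\fh_\nu}\widehat{f^\flat}(Y)\,dY.
\]
\end{enumerate}
The same statements hold for general linear groups, with pairs of norms in place of $(\alpha,\alpha^\#)$.
\end{thm}

Part (1) has the shape of Mazur's inequality between Newton and Hodge polygons. Its first coordinate says that $\depth(\pi)=\depth(\phi_\pi)$ for every $\pi$. Part (3) applies to the character of any representation of any compact open subgroup. For subgroups coming from lattices it takes the following form.

\begin{cor}\label{cor:main}
Let $\fl\subset\fh_\tn$ be a lattice such that $K=\fc(\fl)$ is a group, and let $\fl^\vee$ be its dual lattice. Then
\[
\{\slp(\phi_\pi)\mid\pi^K\neq0\}=\{\slp(Y)\mid Y\in\fl^\vee\}.
\]
Moreover, the law of $\slp(\phi_\pi)$ for the probability measure $\vol(K)\dim(\pi^K)\,d\pi$ is the law of $\slp(Y)$ for a Haar-random element $Y$ of $\fl^\vee$.
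\end{cor}

This is what the orbit method predicts. The point is that it holds exactly, with no condition relating $p$ to the rank. When $p\leq\dim V$, the exponential map is not available on $\fh_\tn$, maximal tori can be wildly ramified, and parameters need not come from characters of tori.

We recall related work. Cotner and Feng \cite{CF} proved that the Fargues--Scholze correspondence preserves depth for tame groups when $p$ does not divide the order of the Weyl group. For cuspidal representations of symplectic groups and odd $p$, Blondel, Henniart and Stevens \cite{BHS} used types to match wild inertia with endo-classes. On the analytic side, Bezrukavnikov, Kazhdan and Varshavsky \cite{BKV} expressed the projector to depth $\leq r$ as an Euler--Poincar\'e sum and as a Fourier transform, building on Schneider--Stuhler \cite{SS} and Meyer--Solleveld \cite{MS}. Our construction of projectors follows their idea, and our fixed point formula extends the character formula of \cite{MS}. For large $p$, Kim and Murnaghan \cite{KM} expanded characters near the identity in Fourier transforms of non-nilpotent orbits, and Kim, Spice and Varma \cite{KSV} described projectors attached to good cosets. For general linear groups, subgroups indexed by partitions, similar to ours, appear in the newform theory of Atobe, Kondo and Yasuda \cite{AKY}.

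Let us explain the proof. In \cite{GV,Oi}, the endoscopic character relation is used to compare the radii of two character expansions. A radius is one number, and the theorems which control it require large $p$. We keep their use of the semisimple descent, but we compare supports of Fourier transforms. There are four steps.
\begin{enumerate}
\item The pairs of norms of type $\preceq\lambda$ form a convex set, and the attached groups satisfy $K_c\subset K_aK_b$ when $c$ lies between $a$ and $b$. Integrating their idempotents against the Euler characteristic gives a Bernstein projector, whose Fourier transform can be read off.
\item A fixed point formula shows that, up to conjugation, every test function on the topologically unipotent set is a sum of explicit \textit{coset functions}. Each of these has a single slope sequence, both spectrally and on the Fourier side.
\item The semisimple descent of a coset function is a coset function.
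\item Transfer on Lie algebras commutes with the Fourier transform, by Waldspurger's theorems, and therefore respects slopes.
\end{enumerate}

Our results have the following limits. They concern the slopes, and not the whole restriction of $\phi_\pi$ to wild inertia. They do not cover exceptional groups. They are false for $p=2$: a simple supercuspidal representation of $\Sp_2(\Q_2)$ has depth $1/2$, while its parameter has three slopes equal to $1/3$ (see \cite{GR}). As in \cite{GV,Oi}, we take the endoscopic classification as given. Sections \ref{sec:level} and \ref{sec:char} do not use it.

The paper is organized as follows. Section \ref{sec:pre} fixes notation and states the results which we quote. In Section \ref{sec:level} we construct the projectors and define the slopes of a representation. In Section \ref{sec:char} we study characters and settle the case of general linear groups. In Section \ref{sec:packet} we evaluate the slopes in an $L$-packet.

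\medbreak
\noindent{\bfseries Notation.}\quad
Throughout, $p$ is odd and $F$ is a finite extension of $\Q_p$, with integers $\mathcal{O}$ and maximal ideal $\mathfrak{p}$. The valuation on $\overline F$ satisfies $\val(F^\times)=\Z$. We fix a character $\psi$ of $F$ which is trivial on $\mathfrak p$ and nontrivial on $\mathcal O$. We identify groups with their $F$-points.

\section{Basic preliminaries}\label{sec:pre}

\subsection{Groups and exponential maps}
Let $E$ be $F$ or a quadratic extension of $F$, and $V$ an $E$-vector space of dimension $N$. Put $G=\GL_E(V)$, $\fg=\End_E(V)$ and $\langle X,Y\rangle=\mathrm{Tr}_{E/F}\tr(XY)$. Let $\Lambda^\perp$ denote the annihilator of a lattice $\Lambda\subset\fg$ under $\psi\langle\,,\rangle$.

The letter $J$ denotes either $G$ or a \textit{classical group}, and $\fj$ denotes its Lie algebra. In the classical case, $V$ carries a nondegenerate $\pm$-hermitian form $h$ relative to $E/F$, with adjoint $X\mapsto X^*$. We put $\theta(g)=(g^*)^{-1}$, and $J=G_\theta$ is the identity component of $G^\theta$. Since $p$ is odd, a $*$-stable lattice $\Lambda$ is the sum of its two eigenspaces. So the annihilator of $\Lambda\cap\fj$ in $\fj$ is $\Lambda^\perp\cap\fj$. We write $\fl^\vee$ for the annihilator in $\fj$ of a lattice $\fl\subset\fj$.

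Let $\fj_\tn$ be the set of $X\in\fj$ with $X^n\to0$, and $J_\tu$ the set of $g\in J$ with $(g-1)^n\to0$. Both are open and closed. We fix a series
\[
\fe(T)=1+uT+\cdots\in\Z_p[[T]],\qquad u\in\Z_p^\times,
\]
with $\fe(T)\fe(-T)=1$ if $J$ is classical. An example is the Cayley transform $\fc(T)=(1+T/2)/(1-T/2)$. The inverse series is also integral. Hence $\fe$ is an equivariant homeomorphism $\fj_\tn\to J_\tu$, and it maps $\Lambda\cap\fj$ onto $(1+\Lambda)\cap J$ for each lattice $\Lambda\subset\fg_\tn$ closed under multiplication.

The differential of $\fe$ at $X$, translated to the identity, is a power series in left and right multiplication by $X$ with constant term $u$. Its eigenvalues are units, so we can choose Haar measures such that every $\fe$ preserves them. For $f\in C_c^\infty(J)$, let $f^\flat$ be $f\circ\fe$ extended by zero. For a distribution $\Theta$ on $J$ or on $J_\tu$, let $\Theta^\flat$ be its pullback to $\fj_\tn$, extended by zero. We put $\widehat\xi(Y)=\int_\fj\xi(X)\psi\langle X,Y\rangle\,dX$, and $dY$ is the dual measure.

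\subsection{Slopes}
A \textit{slope sequence} is a sequence $\lambda_1\geq\lambda_2\geq\cdots\geq0$ of real numbers, almost all zero. Put $S_k(\lambda)=\lambda_1+\dots+\lambda_k$, so that $\mu\preceq\lambda$ means $S_k(\mu)\leq S_k(\lambda)$ for all $k$. Define $\lambda\wedge\mu$ by $S_k(\lambda\wedge\mu)=\min\{S_k(\lambda),S_k(\mu)\}$, and let $\lambda\sqcup\mu$ be the union with multiplicities.

For $Y\in\fg$ we define $\slp(Y)$ as in the introduction. By the theory of Newton polygons, $k\mapsto S_k(\slp(Y))$ is the least concave nondecreasing function such that
\begin{equation}\label{eq:newton}
S_k(\slp(Y))\geq-\val\tr(\wedge^kY)\qquad(0\leq k\leq N).
\end{equation}
Thus the sets $\fj_\nu=\{Y\in\fj\mid\slp(Y)=\nu\}$ are open and closed. For a given $\lambda$, only finitely many $\fj_\nu$ with $\nu\preceq\lambda$ are nonempty. Define an operator $T_\nu$ on $C_c^\infty(\fj)$ by
\[
\widehat{T_\nu\xi}=\one_{\fj_\nu}\widehat\xi.
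\]
It commutes with conjugation, it does not change if $\langle\,,\rangle$ is multiplied by a unit, and $\xi=\sum_\nu T_\nu\xi$ is a finite sum.

An $L$-parameter $\phi$ of $J$ gives a representation $M$ of $W_E$, through the standard representation of the dual group. Since $E/F$ is tame, $W_E$ contains the ramification groups $I_F^{s+}$ for $s\geq0$. We define $\slp(\phi)$ by requiring that the number of its terms greater than $s$ be the codimension of $M^{I_F^{s+}}$.

\subsection{The endoscopic character relation and the semisimple descent}\label{ssec:endo}
Let $H$ be a quasi-split classical group. It is a twisted endoscopic group for a pair $(G,\theta)$ as above, on a space which may differ from the defining space of $H$:
\[
\begin{array}{c|cccc}
H&\Sp_{2n}&\SO_{2n+1}&\SO_{2n}&\mathrm{U}_N\\\hline
G&\GL_{2n+1}(F)&\GL_{2n}(F)&\GL_{2n}(F)&\GL_N(E)\\
G_\theta&\SO_{2n+1}&\Sp_{2n}&\Sp_{2n}&\mathrm{U}_N
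\end{array}
\]
For even orthogonal groups, packets are taken up to the outer automorphism given by the full orthogonal group, and characters are averaged over it. We use the following known results.

\smallskip
(A) (\cite[Theorems 1.5.1, 2.2.1]{Art}, \cite[Theorems 2.5.1, 3.2.1]{Mok}.) The tempered dual of $H$ is partitioned into finite packets $\Pi_\phi^H$. Let $\Theta_\phi^H$ be the sum of the characters in $\Pi_\phi^H$. Let $\pi_\phi^G$ be the representation of $G$ with parameter $\phi$, and $\Theta^G_{\phi,\theta}$ its twisted character. Then $\Theta^G_{\phi,\theta}(f)=\Theta^H_\phi(f^H)$ whenever $f^H$ is a transfer of $f\in C_c^\infty(G\rtimes\theta)$.

\smallskip
(B) (\cite[Lemmas 10.4.2, 4.2.4]{GV}, \cite[Proposition 3.2, Lemma 3.6]{Oi}.) Let $\mathcal U$ be the set of $G$-conjugates of $G_{\theta,\tu}\rtimes\theta$. A function $f_\theta\in C_c^\infty(G_{\theta,\tu})$ is a \textit{semisimple descent} of $f\in C_c^\infty(\mathcal U)$ if their normalized orbital integrals at $\gamma$ and $\gamma\rtimes\theta$ agree for all strongly regular $\gamma\in G_{\theta,\tu}$. Every $f_\theta$ is a descent of some $f$. If $K\subset G_\tu$ is a compact open subgroup and $C\subset G_{\theta,\tu}$ is compact, open and stable under conjugation by $K\cap G^\theta$, then $\vol(K\cap G^\theta)^{-1}\one_C$ is a descent of $\vol(K)^{-1}\one_{C'}$. Here $C'$ is the set of $K$-conjugates of $C\rtimes\theta$.

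\smallskip
(C) (\cite[Lemmas 6.6.4, 7.7.2]{GV}, \cite[Proposition 4.1]{Oi}.) There is a notion of matching between functions on $\fg_\theta$ and on $\fh$. It is nonstandard endoscopic transfer in the first two columns, standard transfer in the third, and equality of stable orbital integrals in the fourth. Put $\fc'(T)=\fc(T/2)^2$ in the first two columns and $\fc'(T)=\fc(T)^2$ in the others. If $f_\theta$ is a descent of $f$, then $f^H\in C_c^\infty(H_\tu)$ is a transfer of $f$ if and only if $f_\theta\circ\fc$ and $f^H\circ\fc'$ match. The statements (B) and (C) require only that $p$ be odd.

\smallskip
(D) (Waldspurger, using Ng\^o's fundamental lemma; see \cite[1.8]{W08}, \cite[4.10]{W14}, \cite[Theorem 4.1.3]{KV}.) On Lie algebras, standard and nonstandard transfers exist, and they commute with the Fourier transform up to a nonzero constant. This includes transfer from an inner form to the quasi-split form.

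In our cases, corresponding elements have the same nonzero eigenvalues, and the compatible bilinear forms are the trace forms. Both statements hold up to powers of $2$ which depend on conventions and are units. Hence \textit{matching is preserved by $T_\nu$ and by restriction to the topologically nilpotent sets}.

\smallskip
(E) (\cite{MR}.) If $H'$ is a special orthogonal or unitary group with quasi-split form $H$, its tempered dual is also partitioned into packets, and $\Theta_\phi^{H'}(f')=\pm\Theta_\phi^H(f)$ whenever $f$ is a transfer of $f'$. For all our groups, the parameters of nontempered representations are defined by the Langlands classification.

\subsection{Norms}
A \textit{norm} on $V$ is a function of the form $\alpha(\sum x_iv_i)=\min_i\{\val(x_i)+\alpha(v_i)\}$ for some basis $(v_i)$, which is then said to split $\alpha$. Any two norms are split by a common basis. The set $\cN$ of norms is the extended building of $G$ (\cite{BT}). It is a proper CAT(0) space, whose geodesics are the segments in the Euclidean spaces of norms split by a fixed basis. We have $|\alpha(v)-\alpha'(v)|\leq d(\alpha,\alpha')$ for $v\neq0$. We use freely that in such a space local geodesics are geodesics, closed convex sets have unique nearest points, and a group with a bounded orbit in a closed convex invariant set has a fixed point there (\cite[II.1, II.2]{BH}).

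For $\alpha,\beta\in\cN$, define the lattice
\[
\fg^{>}(\alpha,\beta)=\{X\in\fg\mid\beta(Xv)>\alpha(v)\text{ for all }v\neq0\},
\]
and define $\fg^{\geq}(\alpha,\beta)$ likewise. If $(v_i)$ splits $\alpha$, $(w_j)$ splits $\beta$ and $Xv_i=\sum_jX_{ji}w_j$, the condition reads $\val(X_{ji})>\alpha(v_i)-\beta(w_j)$.

\begin{lem}\label{lem:norms}
For $a=(\alpha,\beta)\in\cN\times\cN$, put $\fk_a=\fg^>(\alpha,\beta)$.
\begin{enumerate}
\item We have $\fk_a^\perp=\fg^\geq(\beta,\alpha)$.
\item We have $\fk_a\subset\fk_b$ for all $b$ near $a$, and $\fk_a$ takes finitely many values on a compact set.
\item If $c\in[a,b]$, then $\fk_c\subset\fk_a+\fk_b$.
\end{enumerate}
In particular, $\{a\mid\fk_a\subset\Lambda\}$ is closed and convex for every subgroup $\Lambda$ of $\fg$, and so is $\{a\mid Y\in\fk_a^\perp\}$ for every $Y\in\fg$.
\end{lem}

\begin{proof}
Assertion (1) is checked on each matrix entry, using that $\psi\circ\mathrm{Tr}_{E/F}$ is trivial on $\mathfrak p_E$ and not on $\mathcal O_E$. The numbers $\beta(Xv)-\alpha(v)$ lie in finitely many cosets of $\Z$, so the positive ones are bounded away from zero. This gives the first part of (2). On a compact set, $\fk_a$ lies between two fixed lattices, which gives the second part. For (3), choose $(v_i)$ splitting the first components of $a$ and $b$, and $(w_j)$ splitting the second components. The bound for each entry is then an affine function on $[a,b]$, so it is smallest at an endpoint.
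\end{proof}

In the classical case, the dual norm is $\alpha^\#(v)=\inf_{w\neq0}\{\val h(v,w)-\alpha(w)\}$. Duality is an order-reversing isometric involution of $\cN$, and $\fg^>(\alpha,\beta)^*=\fg^>(\beta^\#,\alpha^\#)$. The same holds for $\fg^\geq$. The building of $J$ is the set of self-dual norms. For $J$ classical or general linear, $x$ in its building and $r\geq0$, we have (\cite{BT,Lem})
\begin{equation}\label{eq:MP}
J_{x,r+}=J\cap\bigl(1+\fg^>(x+r/2,\,x-r/2)\bigr).
\end{equation}

\section{Congruence subgroups attached to pairs of norms}\label{sec:level}

\subsection{Convexity}
If $J=G$, let $\B$ be the set of $a=(\alpha,\beta)\in\cN\times\cN$ with $\beta\leq\alpha$. This condition says that $1\in\fg^\geq(\beta,\alpha)$, so it is closed and convex. If $J$ is classical, let $\B$ be the subset fixed by the isometry $\theta(\alpha,\beta)=(\beta^\#,\alpha^\#)$. Note that $\fk_{\theta a}=\fk_a^*$.

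For $a\in\B$, the lattice $\fk_a$ is closed under multiplication and lies in $\fg^>(\alpha,\alpha)\cap\fg^>(\beta,\beta)$. Hence
\[
K_a=(1+\fk_a)\cap J=\fe(\fk_a\cap\fj)
\]
is an open pro-$p$ subgroup of $J$. The \textit{type} $t(a)$ is the slope sequence formed by the numbers $\alpha(v_i)-\beta(v_i)$, where $(v_i)$ splits both norms. It is invariant under $G$ and $\theta$. For $a=(\alpha,\alpha^\#)$ we recover $K_\alpha$ and $t(\alpha)$. We put
\[
\B_\lambda=\{a\in\B\mid t(a)\preceq\lambda\}.
\]

\begin{lem}\label{lem:mazur}
The set $\B_\lambda$ is closed and convex. An element $Y\in\fj$ lies in $\fk_a^\perp$ for some $a\in\B_\lambda$ if and only if $\slp(Y)\preceq\lambda$.
\end{lem}

\begin{proof}
The inequality $S_k(t(a))\leq s$ means that $\wedge^k\alpha\leq\wedge^k\beta+s$ as norms on $\wedge^kV$. The map $\alpha\mapsto\wedge^k\alpha$ is continuous and affine on geodesics. So this condition is closed and convex, by Lemma \ref{lem:norms} for $\wedge^kV$.

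Let $Y\in\fk_a^\perp$. In a basis splitting both norms we have $\val(Y_{ji})\geq\beta(v_i)-\alpha(v_j)$. So the principal minor of $Y$ indexed by a set $I$ has valuation at least $-\sum_{i\in I}(\alpha(v_i)-\beta(v_i))$. By \eqref{eq:newton}, we get $\slp(Y)\preceq t(a)$.

Conversely, suppose that $\slp(Y)\preceq\lambda$. Decompose $V=\bigoplus_rV_r$ into $Y$-stable subspaces according to the value $r=\max\{0,-\val(y)\}$ at the eigenvalues $y$. For any norm $\beta_0$ on $V_r$, put
\[
\beta(v)=\min_{0\leq k<\dim V_r}\{\beta_0(Y^kv)+kr\},\qquad\alpha=\beta+r.
\]
The Cayley--Hamilton theorem gives $\alpha(Yv)\geq\beta(v)$. The direct sum over $r$ is a pair $a$ of type $\slp(Y)$ with $Y\in\fk_a^\perp$. In the classical case, $Y^*=-Y$ shows that $Y\in\fk_{\theta a}^\perp$ too, and we take the midpoint of $a$ and $\theta a$.
\end{proof}

The rest of the paper depends on the following proposition.

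\begin{prop}\label{prop:product}
If $a,b\in\B$ and $c\in[a,b]$, then $K_c\subset K_aK_b$.
\end{prop}

\begin{proof}
First let $J=G$. Write $a=(\alpha_0,\beta_0)$, $b=(\alpha_1,\beta_1)$ and $c=(\alpha_s,\beta_s)$ with $0<s<1$. Let $g=1+Z$ with $Z\in\fk_c$. Then $Z\in\fg^>(\beta_s,\beta_s)$, so $g$ fixes a neighborhood of $\beta_s$ by Lemma \ref{lem:norms} (2). Hence the path $[\beta_0,\beta_s]$ followed by $g[\beta_s,\beta_1]$ is a local geodesic, and thus a geodesic. It follows that $c$ also lies on the segment from $a$ to $(\alpha_1,g\beta_1)$. Lemma \ref{lem:norms} (3) gives
\[
Z\in\fk_a+\fg^>(\alpha_1,g\beta_1)=\fk_a+g\fk_b.
\]
If $Z=X-gX'$ with $X\in\fk_a$ and $X'\in\fk_b$, then $g=(1+X)(1+X')^{-1}$.

Now let $J$ be classical and $g\in K_c$. Write $g=kk'$ with $k\in1+\fk_a$ and $k'\in1+\fk_b$. The element $k^{-1}\theta(k)=k'\theta(k')^{-1}$ lies in the pro-$p$ group $1+(\fk_a\cap\fk_b)$ and is inverted by $\theta$. So is its unique square root $w$ in this group. Then $kw$ and $w^{-1}k'$ are fixed by $\theta$. They lie in $J$ since they are topologically unipotent.
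\end{proof}

\subsection{Bernstein projectors}
Let $\cH$ be the Hecke algebra of $J$, with convolution written as a product. Let $\delta_g$ be the Dirac measure at $g$, and $e_a=\vol(K_a)^{-1}\one_{K_a}$. By a \textit{projection} we mean a self-adjoint idempotent $e\in\cH$. It satisfies $e(1)=\|e\|_{L^2}^2$, so $e(1)=0$ implies $e=0$.

Nonempty compact convex subsets of $\B$ are contractible. By the Mayer--Vietoris sequence, every finite union $Z$ of such sets has an Euler characteristic $\chi(Z)$ in \v Cech cohomology, and $\chi$ satisfies inclusion--exclusion. So there is a linear form $\int d\chi$ on the span of the functions $\one_Z$ with $\int\one_Z\,d\chi=\chi(Z)$.

Let $C\subset\B$ be compact and convex. The set $\cL(C)=\{\fk_a\mid a\in C\}$ is finite. For $\Lambda\in\cL(C)$, the set $C_\Lambda=\{a\in C\mid\fk_a\subset\Lambda\}$ is compact and convex. By M\"obius inversion, any function on $C$ which depends only on $\fk_a$ is a linear combination of the $\one_{C_\Lambda}$. We may therefore define
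\[
e_C=\int_Ce_a\,d\chi(a)\in\cH,\qquad e_\emptyset=0.
\]
This is an integral linear combination of the $e_a$ with $a\in C$.

\begin{lem}\label{lem:eC}
We have $e_Ce_b=e_be_C=e_b$ for $b\in C$. Hence $e_C$ is a projection.
\end{lem}

\begin{proof}
The function $e_ae_b$ is the normalized characteristic function of $K_aK_b$. By M\"obius inversion, $a\mapsto e_ae_b$ is a linear combination of the characteristic functions of the sets $Z_S=\{a\in C\mid K_aK_b\subset S\}$, where $S$ runs over the values of $K_aK_b$. Each $Z_S$ is a union of sets $C_\Lambda$. By Proposition \ref{prop:product} it is star-shaped around $b$. So $\chi(Z_S)=1=\one_{Z_S}(b)$, and the integral of $a\mapsto e_ae_b$ is its value $e_b$ at $b$. Taking adjoints gives $e_be_C=e_b$.
\end{proof}

\begin{prop}\label{prop:proj}
For each $\lambda$ there is an idempotent $z_{\preceq\lambda}$ of the Bernstein center with the following properties.
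\begin{enumerate}
\item It acts as $1$ on an irreducible $\pi$ if and only if $\pi^{K_a}\neq0$ for some $a\in\B_\lambda$.
\item For $f\in\cH$, we have $z_{\preceq\lambda}f=e_Cf=fe_C$ for all large compact convex $C\subset\B_\lambda$.
\item For $f\in\cH$, we have $(z_{\preceq\lambda}f)(1)=\int_{\slp(Y)\preceq\lambda}\widehat{f^\flat}(Y)\,dY$.
\item We have $z_{\preceq\lambda}z_{\preceq\mu}=z_{\preceq\lambda\wedge\mu}$.
\end{enumerate}
\end{prop}

\begin{proof}
Since $\delta_ge_a=e_{ga}\delta_g$, the space $\mathcal I=\sum_{a\in\B_\lambda}e_a\cH=\sum_{a\in\B_\lambda}\cH e_a$ is a two-sided ideal. Let $e$ be the idempotent of a compact open subgroup. The ring $e\cH e$ is Noetherian (\cite{Ber}), so $e\mathcal Ie$ is finitely generated as a left ideal and as a right ideal. By Lemma \ref{lem:eC}, for large $C$ the element $e_C$ acts as the identity on $e\mathcal Ie$ from both sides. Thus $ee_Ce$ is an identity element of the ideal $e\mathcal Ie$, hence a central idempotent of $e\cH e$. By uniqueness of identity elements, these are compatible as $e$ varies. They define $z_{\preceq\lambda}$, and $z_{\preceq\lambda}\cH=\mathcal I$. This proves (1). It also proves (2), since $e_Cf=e_Cz_{\preceq\lambda}f=z_{\preceq\lambda}f$ for large $C$, and similarly on the right.

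By Fourier inversion, $(e_af)(1)$ is the integral of $\widehat{f^\flat}$ over $\fk_a^\perp\cap\fj$. For each $Y$, the set $\{a\in C\mid Y\in\fk_a^\perp\}$ is compact and convex, so its Euler characteristic is $1$ unless it is empty. Hence $(e_Cf)(1)$ is the integral of $\widehat{f^\flat}$ over $\bigcup_{a\in C}\fk_a^\perp\cap\fj$. Letting $C$ grow, we get (3) from Lemma \ref{lem:mazur}.

As $\B_{\lambda\wedge\mu}\subset\B_\mu$, the element $z=z_{\preceq\mu}-z_{\preceq\lambda\wedge\mu}$ is an idempotent. For $a\in\B_\lambda$, the function $ze_a$ is a projection. By (3), its value at $1$ is the volume of the set of $Y\in\fk_a^\perp\cap\fj$ with $\slp(Y)\preceq\mu$ and $\slp(Y)\not\preceq\lambda$. This set is empty, so $ze_a=0$. Thus $zz_{\preceq\lambda}=0$, which gives (4).
\end{proof}

An element $z$ of the center is determined by the distribution $f\mapsto(zf)(1)$. So by (3) and (4), the assignment $\one_{\{\slp\preceq\lambda\}}\mapsto z_{\preceq\lambda}$ extends to an algebra homomorphism on the span of these functions on $\fj$. By M\"obius inversion, this span contains each $\one_{\fj_\nu}$. Their images $z_\nu$ are orthogonal idempotents which satisfy
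\begin{equation}\label{eq:znu}
z_{\preceq\lambda}=\sum_{\nu\preceq\lambda}z_\nu,\qquad(z_\nu f)(1)=\int_{\fj_\nu}\widehat{f^\flat}(Y)\,dY.
\end{equation}
They do not depend on $\fe$. The groups $K_a$ form a basis of neighborhoods of $1$, so $f=\sum_\nu z_\nu f$ is a finite sum for every $f\in\cH$.

\subsection{Slopes of representations}

\begin{defn}
For an irreducible smooth representation $\pi$ of $J$, let $\slp(\pi)$ be the unique $\nu$ such that $z_\nu$ acts as $1$ on $\pi$.
\end{defn}

\begin{thm}\label{thm:level}
\begin{enumerate}
\item If $\pi^{K_a}\neq0$, then $\slp(\pi)\preceq t(a)$, and equality holds for some such $a$. The first term of $\slp(\pi)$ is $\depth(\pi)$.
\item For $f\in\cH$, we have $\int_{\slp(\pi)=\nu}\tr\pi(f)\,d\pi=\int_{\fj_\nu}\widehat{f^\flat}(Y)\,dY$.
\item Let $\fl\subset\fj_\tn$ be a lattice and $Y_0\in\fj$. Suppose that $K=\fe(\fl)$ is a group and that $\omega(\fe(X))=\psi\langle X,Y_0\rangle$ is a character of $K$. Then
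\[
\int_{\slp(\pi)=\nu}\dim\Hom_K(\omega,\pi)\,d\pi=\vol\bigl((Y_0+\fl^\vee)\cap\fj_\nu\bigr).
\]
Some irreducible $\pi$ with $\slp(\pi)=\nu$ contains $\omega$ if and only if $Y_0+\fl^\vee$ meets $\fj_\nu$.
\end{enumerate}
\end{thm}

\begin{proof}
By \eqref{eq:znu} and Proposition \ref{prop:proj} (1), we have $\slp(\pi)\preceq\lambda$ if and only if $\pi^{K_a}\neq0$ for some $a$ with $t(a)\preceq\lambda$. This gives the first sentence of (1). By \eqref{eq:MP}, it follows that $\slp(\pi)_1\leq\depth(\pi)$. Conversely, let $a=(\alpha,\beta)\in\B$ and $r=t(a)_1$. The midpoint $x$ of $\alpha$ and $\beta$ lies in the building of $J$, and $x-r/2\leq\beta\leq\alpha\leq x+r/2$. So $J_{x,r+}\subset K_a$, which gives the opposite inequality.

Assertion (2) is \eqref{eq:znu} together with the Plancherel formula for $z_\nu f$. For (3), take $f=\vol(K)^{-1}\overline\omega$, so that $\widehat{f^\flat}=\one_{Y_0+\fl^\vee}$. The projection $z_\nu f$ is nonzero if and only if it acts nontrivially on some irreducible representation, and also if and only if $(z_\nu f)(1)\neq0$.
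\end{proof}

\section{Fourier transform of characters}\label{sec:char}

For functions on $J$ or on $\fj$, we write $f\equiv f'$ if every $J$-invariant distribution takes the same value on $f$ and $f'$. We have $f_1f_2\equiv f_2f_1$ in $\cH$. The relation $\equiv$ is preserved by $z_\nu$, by $f\mapsto f^\flat$ and by $T_\nu$, because these maps commute with conjugation. If $e$ is an idempotent orthogonal to $e'=\delta_ge\delta_{g^{-1}}$, then
\begin{equation}\label{eq:moved}
\delta_ge=e'(\delta_ge)\equiv(\delta_ge)e'=0.
\end{equation}

\subsection{A fixed point formula}

\begin{prop}\label{prop:fixed}
Let $C\subset\B$ be compact and convex, and let $g\in J$ satisfy $gC=C$. Let $C^g$ be the set of fixed points of $g$ in $C$. Then $\delta_ge_C\equiv\delta_ge_{C^g}$.
\end{prop}

\begin{proof}
We use induction on the size of $\cL(C)$, the empty case being trivial. Fix $x\in C^g$. Let $\mathcal D$ be the finite family of the nonempty sets among the $C_\Lambda$ and the $C_\Lambda\cap C^g$. Each $D\in\mathcal D$ has a unique point nearest to $x$. These points form a finite $g$-stable set $A$. For $a\in A$, put
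\[
C_a=\{b\in C\mid d(a,b)\leq\rho,\ d(x,b)\leq d(x,a)-\varepsilon\}.
\]
We choose $\rho>0$ so small that, for every $a\in A$, the closed ball of radius $\rho$ around $a$ meets only those $D\in\mathcal D$ which contain $a$, and $\fk_a\subset\fk_b$ for all $b$ in this ball. If $a\in D$ is not the nearest point of $D$, then $d(x,\cdot)$ decreases strictly as we move from $a$ toward that point. We choose $\varepsilon>0$ so small that $C_a$ meets $D$ in all these cases.

For $D\in\mathcal D$ and $a\in A$, the number $\one_D(a)-\chi(C_a\cap D)$ is now $1$ if $a$ is the nearest point of $D$, and $0$ otherwise. Its sum over $A$ is therefore $\chi(D)$. By linearity we obtain
\begin{equation}\label{eq:morse}
e_C=\sum_{a\in A}(e_a-e_{C_a}),\qquad e_{C^g}=\sum_{a\in A\cap C^g}(e_a-e_{C_a\cap C^g}).
\end{equation}
Since $e_ae_b=e_be_a=e_b$ for $b\in C_a$, each $m_a=e_a-e_{C_a}$ is a projection. Their sum $e_C$ is a projection, so they are mutually orthogonal, as one sees from their action on $L^2(J)$. We have $\delta_gm_a\delta_{g^{-1}}=m_{ga}$. Hence \eqref{eq:moved} gives
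\[
\delta_ge_C\equiv\sum_{a\in A\cap C^g}\delta_g(e_a-e_{C_a}).
\]
For $a\in A\cap C^g$, the set $C_a$ is convex and $g$-stable. If $\cL(C_a)\neq\cL(C)$ for all these $a$, we conclude by induction and \eqref{eq:morse}. Otherwise, some $a\in C^g$ satisfies $\fk_a\subset\fk_b$ for all $b\in C$. Then $e_C=e_Ce_a=e_a$ by Lemma \ref{lem:eC}, and likewise $e_{C^g}=e_a$.
\end{proof}

\subsection{Coset functions}
For $a=(\alpha,\beta)\in\B$, put
\[
\fa_a=\fg^\geq(\alpha,\alpha)\cap\fg^\geq(\beta,\beta),\qquad
\fri_a=\fg^\geq(\alpha,\beta)\cap\fg^>(\alpha,\alpha)\cap\fg^>(\beta,\beta).
\]
Then $\fa_a$ is an order, and $\fa_a^\times$ is the stabilizer of $a$ in $G$. The lattices $\fk_a\subset\fri_a$ are topologically nilpotent two-sided ideals of $\fa_a$, and $\fri_a^2\subset\fk_a$. In the classical case, all three are $*$-stable.

For $Y\in\fk_a^\perp\cap\fj$, the formula $\omega_Y(1+Z)=\psi\langle Z,Y\rangle$ defines a character of $1+\fri_a$. Put $I_a=(1+\fri_a)\cap J$. Since $\fe(Z)\in1+uZ+\fk_a$ for $Z\in\fri_a$, the restrictions of the $\omega_Y$ are all the characters of the abelian group $I_a/K_a$. Two of them agree if and only if the elements $Y$ are congruent modulo $\fri_a^\perp$. Let $e_{a,Y}\in\cH$ be the projection $\vol(I_a)^{-1}\overline{\omega_Y}\one_{I_a}$.

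\begin{lem}\label{lem:rigid}
Let $Y\in\fk_a^\perp$ satisfy $\slp(Y)=t(a)$. Then every element of $Y\fa_a^\times+\fri_a^\perp$ has the slope sequence $t(a)$.
\end{lem}

\begin{proof}
Take a basis splitting both norms, put $\alpha_i=\alpha(v_i)$ and $\beta_i=\beta(v_i)$, and order it so that $t=t(a)$ has the terms $t_i=\alpha_i-\beta_i$. Call $k$ a corner if $t_k>t_{k+1}$. For a corner $k$, the set $I_0=\{1,\dots,k\}$ is the only $k$-element set $I$ with $\sum_{i\in I}t_i=S_k(t)$. Let $\Delta_k$ be the principal minor indexed by $I_0$. By \eqref{eq:newton} and the bound for minors in Lemma \ref{lem:mazur}, an element $Y'\in\fk_a^\perp$ satisfies $\slp(Y')=t$ if and only if
\begin{equation}\label{eq:corner}
\val\Delta_k(Y')=-S_k(t)\quad\text{for all corners }k.
\end{equation}

If $t_i,t_j>0$, then the only condition on the entry $X_{ij}$ of $X\in\fri_a$ is $\val(X_{ij})\geq\alpha_j-\beta_i$. So the elements $W$ of $\fri_a^\perp$ satisfy the strict inequality $\val(W_{ji})>\beta_i-\alpha_j$ for such $i,j$. Adding $W$ to $Y'$ therefore does not affect \eqref{eq:corner}.

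Next let $w\in\fa_a$. The Cauchy--Binet formula gives
\[
\Delta_k(Y'w)=\sum_I\det(Y'_{I_0,I})\det(w_{I,I_0}).
\]
Since $\val(w_{ji})\geq\alpha_i-\alpha_j$, the term indexed by $I$ has valuation at least $-\sum_{i\in I}t_i$, and $\Delta_k(w)$ is integral. So \eqref{eq:corner} for $Y'w$ implies \eqref{eq:corner} for $Y'$. If $Y'\in Y\fa_a^\times$, we apply this with $Y'w=Y$.
\end{proof}

\begin{defn}
A \textit{coset function of slope $\nu$} on $J$ is a function $\delta_ge_{a,Y}$, where $Y\in\fk_a^\perp\cap\fj$ satisfies $\slp(Y)=t(a)=\nu$, and $g\in J_\tu$ satisfies $ga=a$ and $gYg^{-1}\in Y+\fri_a^\perp$.
\end{defn}

\begin{prop}\label{prop:coset}
\begin{enumerate}
\item A coset function $f$ of slope $\nu$ is supported on $J_\tu$, and satisfies $z_\nu f=f$ and $T_\nu f^\flat=f^\flat$.
\item Every $f\in C_c^\infty(J_\tu)$ is equivalent under $\equiv$ to a finite linear combination of coset functions.
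\item For every irreducible $\pi$, there is a coset function $e_{a,Y}$ of slope $\slp(\pi)$ with $\pi(e_{a,Y})\neq0$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $t(a)=\nu$ and $Y\in\fk_a^\perp\cap\fj$. The Fourier transform of $e_{a,Y}^\flat$ is the characteristic function of $uY+(\fri_a^\perp\cap\fj)$. By Lemma \ref{lem:rigid}, this coset lies in $\fj_\nu$ if $\slp(Y)=\nu$, and is disjoint from $\fj_\nu$ otherwise. Evaluating the projections $z_\mu e_{a,Y}$ at $1$ by \eqref{eq:znu}, we get
\begin{equation}\label{eq:exact}
z_\nu e_{a,Y}=\begin{cases}e_{a,Y}&\text{if }\slp(Y)=\nu,\\0&\text{otherwise.}\end{cases}
\end{equation}
As $e_a$ is the sum of the distinct $e_{a,Y}$, assertion (3) follows from \eqref{eq:exact} and Theorem \ref{thm:level} (1).

We prove (1). Let $f=\delta_ge_{a,Y}$. The equality $z_\nu f=f$ follows from \eqref{eq:exact}. Write $g=\fe(X)$, so that $X\in\fa_a\cap\fj_\tn$. Since $\fri_a$ is a topologically nilpotent ideal, $X+\fri_a$ is topologically nilpotent, and $\fe$ maps $X+(\fri_a\cap\fj)$ onto $gI_a$. Modulo $\fri_a^\perp$, the element $Y$ commutes with $g$, hence with every integral power series in $X$. For $Z\in\fri_a$ we have
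\[
(X+Z)^n\in X^n+\sum_{i=0}^{n-1}X^iZX^{n-1-i}+\fk_a.
\]
It follows that
\[
\omega_Y\bigl(g^{-1}\fe(X+Z)\bigr)=\psi\langle Z,Yw\rangle,\qquad\text{where }w=\fe(X)^{-1}\frac{d\fe}{dT}(X)\in\fa_a^\times.
\]
In the classical case, the logarithmic derivative of $\fe$ is an even series. So $w^*=w$, and $Yw$ is congruent modulo $\fri_a^\perp$ to the element $(Yw+wY)/2$ of $\fj$. In both cases, $\widehat{f^\flat}$ is therefore supported on $(Yw+\fri_a^\perp)\cap\fj$. This set lies in $\fj_\nu$ by Lemma \ref{lem:rigid}.

We prove (2). The set $J_\tu$ is the union of the open pro-$p$ subgroups of $J$, so we may assume that $f$ is supported on one of them, say $P$. It suffices to treat each $z_\nu f$. Let $C$ be a large ball in $\B_\nu$ centered at a fixed point of $P$. By Proposition \ref{prop:proj} (2), $z_{\preceq\nu}f=fe_C$ is a finite linear combination of functions $\delta_ge_C$ with $g\in P$. By Proposition \ref{prop:fixed}, it is equivalent to a linear combination of functions $\delta_ge_a$ with $g\in P$, $ga=a$ and $t(a)\preceq\nu$.

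Now apply $z_\nu$. We have $z_\nu e_a=0$ unless $\nu\preceq t(a)$, that is, unless $t(a)=\nu$. By \eqref{eq:exact}, we are left with functions $\delta_ge_{a,Y}$ with $\slp(Y)=t(a)=\nu$. If $g$ does not fix the character $\omega_Y$ of $I_a$, such a function is equivalent to $0$ by \eqref{eq:moved}. The others are coset functions.
\end{proof}

\subsection{Characters on the topologically unipotent set}
Let $D$ be an invariant distribution on $\fj$ supported on $\fj_\tn$. We say that $D$ is \textit{pure of slope $\nu$} if $D(T_\mu\xi)=0$ for all $\xi\in C_c^\infty(\fj_\tn)$ and all $\mu\neq\nu$. In that case $D(\xi)=D(T_\nu\xi)$ for these $\xi$. Thus, on $\fj_\tn$, the distribution $D$ is the Fourier transform of an invariant distribution supported on $\fj_\nu$.

\begin{thm}\label{thm:char}
\begin{enumerate}
\item If an invariant distribution $\Theta$ on $J_\tu$ vanishes on all coset functions of slope different from $\nu$, then $\Theta^\flat$ is pure of slope $\nu$.
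\item For every irreducible $\pi$, the distribution $\Theta_\pi^\flat$ is pure of slope $\slp(\pi)$. It does not agree on $\fj_\tn$ with the Fourier transform of any distribution supported outside $\fj_{\slp(\pi)}$.
\end{enumerate}
\end{thm}

\begin{proof}
Let $\xi=f^\flat$ with $f\in C_c^\infty(J_\tu)$. By Proposition \ref{prop:coset}, we have $f\equiv\sum_\mu f_\mu$, where $f_\mu$ is a linear combination of coset functions of slope $\mu$, and then $T_\mu\xi\equiv f_\mu^\flat$. Hence $\Theta^\flat(T_\mu\xi)=\Theta(f_\mu)$, which proves (1).

Since $z_\mu f_\mu=f_\mu$, assertion (1) applies to $\Theta_\pi$ with $\nu=\slp(\pi)$. The last statement follows by evaluating at $e_{a,Y}^\flat$, with $e_{a,Y}$ as in Proposition \ref{prop:coset} (3).
\end{proof}

\subsection{Parabolic induction and general linear groups}

\begin{prop}\label{prop:ind}
Let $\pi$ be an irreducible subquotient of a representation parabolically induced from an irreducible representation $\sigma$ of a Levi subgroup $M$.
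\begin{enumerate}
\item If $J=G$ and $\sigma=\tau_1\boxtimes\dots\boxtimes\tau_k$, then $\slp(\pi)=\bigsqcup_i\slp(\tau_i)$.
\item If $J$ is classical and $\sigma=\tau_1\boxtimes\dots\boxtimes\tau_k\boxtimes\pi_0$, with $\pi_0$ on the classical factor, then $\slp(\pi)=\slp(\pi_0)\sqcup\bigsqcup_i\bigl(\slp(\tau_i)\sqcup\slp(\tau_i)\bigr)$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $\nu$ be the right-hand side. Apply Theorem \ref{thm:char} to each factor of $M$. On each factor, the form $\langle\,,\rangle$ of $\fj$ is the trace form or twice it. So on $\fm_\tn$, the distribution $\Theta_\sigma^\flat$ is the Fourier transform of a distribution supported on $\fm\cap\fj_\nu$.

Let $f=e_{a,Y}$ be as in Proposition \ref{prop:coset} (3). As $f$ is an idempotent, its trace on the induced representation is positive. This trace is $\Theta_\sigma(f_M)$, where $f_M$ is the constant term of $f$, which is supported on $M_\tu$. Let $U$ be the unipotent radical and $\mathfrak u$ its Lie algebra. For $X\in\fm_\tn$, the map $\fe$ carries $X+\mathfrak u$ onto $\fe(X)U$ with unit Jacobian. Hence $f_M^\flat$ is, up to a positive constant, the constant term of $f^\flat$.

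The constant term commutes with the Fourier transform, and the characteristic polynomial is constant on $Y'+\mathfrak u$ for $Y'\in\fm$. Thus the Fourier transform of $f_M^\flat$ is supported on $\fm\cap\fj_{\slp(\pi)}$. Since $\Theta_\sigma(f_M)\neq0$, we get $\slp(\pi)=\nu$.
\end{proof}

\begin{thm}\label{thm:GL}
For every irreducible smooth representation $\pi$ of $G$, we have $\slp(\pi)=\slp(\phi_\pi)$.
\end{thm}

\begin{proof}
The restriction of $\phi_\pi$ to inertia is the sum of the restrictions of the parameters of the supercuspidal support. By Proposition \ref{prop:ind}, we may assume that $\pi$ is supercuspidal, of depth $r$ say. Then $\phi_\pi$ is irreducible, so its $N$ slopes are equal. Their common value is $r$, by depth preservation for $\GL_N$ (\cite[Proposition 4.5]{ABPS}; passing from $E$ to $F$ rescales both depths in the same way). By Theorem \ref{thm:level} (1), we have $\slp(\pi)_1=r$. This finishes the case $r=0$.

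If $r>0$, then $\pi$ contains a simple stratum $[\mathfrak A,m,m-1,b]$ (\cite{Kut,BK}). In particular, there are a hereditary order $\mathfrak A$ with radical $\mathfrak P$ and an element $b$ normalizing $\mathfrak A$, with $b\mathfrak A=\mathfrak P^{-m}$, such that $\pi$ contains the character $1+X\mapsto\psi\langle X,b\rangle$ of $1+\mathfrak P^m$. We apply Theorem \ref{thm:level} (3) with $\fe(T)=1+T$. It gives $\slp(\pi)=\slp(Y)$ for some $Y\in b+\mathfrak P^{1-m}=b(1+\mathfrak P)$. Such an element normalizes $\mathfrak A$, so all its eigenvalues have the same valuation. Hence the $N$ terms of $\slp(\pi)$ are equal to $r$.
\end{proof}

\section{Evaluation of the slopes in an $L$-packet}\label{sec:packet}

Let $H$, $G$ and $\theta$ be as in Section \ref{ssec:endo}.

\subsection{Semisimple descent for coset functions}
The data $(g,a,Y)$ of a coset function $f_\theta$ on $G_\theta$ also define a coset function $f$ on $G$, of the same slope. We put $\tilde f(x\rtimes\theta)=f(x)$. The next result extends \cite[Proposition 3.4, Corollary 3.7]{Oi}, which treat Moy--Prasad subgroups.

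\begin{prop}\label{prop:descent}
The function $\tilde f$ is supported on $\mathcal U$, and $f_\theta$ is a semisimple descent of $\tilde f$.
\end{prop}

\begin{proof}
Put $I=1+\fri_a$. Both $g$ and $\theta$ normalize $I$ and fix its character $\omega_Y$. For $\theta$, this follows from $Y^*=-Y$ and $\theta(1+Z)\in1-Z^*+\fk_a$. Hence $\tilde f$ is supported on $gI\rtimes\theta$ and is invariant under conjugation by $I$.

We claim that each $y\in gI\rtimes\theta$ is $I$-conjugate to an element of $gI^\theta\rtimes\theta$. The group $P$ generated by $g$ and $I$ is pro-$p$, and $\theta$ acts trivially on $P/I$. The limit $s=\lim y^{p^n}$ in $P\rtimes\langle\theta\rangle$ is therefore an element of order $2$ in $I\rtimes\theta$, and it commutes with $y$. Write $s=w^2\rtimes\theta$ with $w\in I$. Then $\theta(w)=w^{-1}$ by uniqueness of square roots, so $s=w(1\rtimes\theta)w^{-1}$. Thus $w^{-1}yw$ lies in $gI\rtimes\theta$ and commutes with $\theta$. This proves the claim.

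Consequently, the level sets of $\vol(I)\tilde f$ are the sets of $I$-conjugates of $C\rtimes\theta$, where $C$ runs over the level sets of $\vol(I^\theta)f_\theta$ in $gI^\theta$. We conclude by (B).
\end{proof}

Let $\phi$ be a tempered parameter of $H$. By (B), the twisted character descends to an invariant distribution on $G_{\theta,\tu}$, whose value at a descent of $f'$ is $\Theta^G_{\phi,\theta}(f')$. Let $D_\phi$ be its pullback to $\fg_{\theta,\tn}$ by $\fc$, extended by zero.

\begin{cor}\label{cor:pure}
The distribution $D_\phi$ is pure of slope $\slp(\phi)$.
\end{cor}

\begin{proof}
Let $f_\theta$ be a coset function of slope $\mu\neq\slp(\phi)$. Since $z_\mu f=f$, Theorem \ref{thm:GL} gives $\pi_\phi^G(f)=0$. Hence $\Theta^G_{\phi,\theta}(\tilde f)=0$. Now apply Proposition \ref{prop:descent} and Theorem \ref{thm:char} (1) for $G_\theta$.
\end{proof}

\subsection{Comparison of Fourier supports}

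\begin{prop}\label{prop:temp}
If $H$ is quasi-split and $\phi$ is tempered, then $\slp(\pi)=\slp(\phi)$ for every $\pi\in\Pi_\phi^H$.
\end{prop}

\begin{proof}
On $H$ we take $\fe=\fc'$. By (A) and (C), we have $D_\phi(\xi)=(\Theta_\phi^H)^\flat(\xi^H)$ whenever $\xi\in C_c^\infty(\fg_\theta)$ and $\xi^H\in C_c^\infty(\fh)$ match. Here no condition on the supports is needed, since both distributions are supported on the topologically nilpotent sets.

Fix $\mu\neq\slp(\phi)$. Let $\Theta_\mu$ be the part of $\Theta_\phi^H$ formed by the members with slope sequence $\mu$. For $H=\SO_{2n}$, the full orthogonal group acts on $\B$ and preserves types. So it preserves slopes of representations, and $\Theta_\mu$ is invariant under the outer automorphism.

Let $\xi\in C_c^\infty(\fg_{\theta,\tn})$ and $\xi^H\in C_c^\infty(\fh_\tn)$ match. By (D), so do $T_\mu\xi$ and $T_\mu\xi^H$. Theorem \ref{thm:char} (2) and Corollary \ref{cor:pure} give
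\begin{equation}\label{eq:vanish}
\Theta_\mu^\flat(\xi^H)=(\Theta_\phi^H)^\flat(T_\mu\xi^H)=D_\phi(T_\mu\xi)=0.
\end{equation}

We check that there are enough such functions $\xi^H$. Let $\fh'\subset\fh_\tn$ be the set of elements with distinct eigenvalues. Since $G_\theta$ is quasi-split, each stable class in $\fh'$ corresponds to a regular semisimple stable class in $\fg_{\theta,\tn}$. This map is injective unless $H=\SO_{2n}$. In that case its fibers are the orbits of the outer automorphism, and the transfer factor is constant on them (see the formulas in \cite{W10}). Let $\xi^H\in C_c^\infty(\fh')$, averaged over the outer automorphism if $H=\SO_{2n}$. On the regular semisimple set, any locally constant compactly supported function of the conjugacy class is the orbital integral of a test function. So $\xi^H$ matches some $\xi\in C_c^\infty(\fg_{\theta,\tn})$.

By \eqref{eq:vanish}, the distribution $\Theta_\mu^\flat$ vanishes on $\fh'$. The complement of $\fh'$ in $\fh_\tn$ has measure zero, and characters are locally integrable (\cite{HC}). So $\Theta_\mu$ vanishes on $H_\tu$. But its value at the idempotent of a small open subgroup $K$ is a combination, with positive coefficients, of the numbers $\dim\pi^K$ for the members $\pi$ with $\slp(\pi)=\mu$. Hence there is no such member.
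\end{proof}

\begin{thm}\label{thm:slope}
Let $J$ be any symplectic, special orthogonal or unitary group over $F$. Then $\slp(\pi)=\slp(\phi_\pi)$ for every irreducible smooth representation $\pi$ of $J$.
\end{thm}

\begin{proof}
First let $\pi$ be tempered, with parameter $\phi$ and $\slp(\pi)=\mu$. Let $H$ be the quasi-split form of $J$, and take $\fe=\fc$ on both groups. This identifies matching on the topologically unipotent sets with matching on the Lie algebras. Let $f=e_{a,Y}$ be as in Proposition \ref{prop:coset} (3), so that $\Theta_\phi^J(f)>0$. Let $\xi\in C_c^\infty(\fh_\tn)$ match $f^\flat$. By (D), $T_\mu\xi$ matches $T_\mu f^\flat=f^\flat$. So (E) gives $(\Theta_\phi^H)^\flat(T_\mu\xi)\neq0$. By Proposition \ref{prop:temp} and Theorem \ref{thm:char}, the distribution $(\Theta_\phi^H)^\flat$ is pure of slope $\slp(\phi)$. Hence $\mu=\slp(\phi)$.

A general $\pi$ is the Langlands quotient of a representation induced from $\tau_1\boxtimes\dots\boxtimes\tau_k\boxtimes\pi_0$, with $\pi_0$ tempered. As a representation of $W_E$, its parameter is the sum of $\phi_{\pi_0}$, the $\phi_{\tau_i}$ and their conjugate duals. A representation and its conjugate dual have the same slopes. We conclude by Proposition \ref{prop:ind} and Theorem \ref{thm:GL}.
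\end{proof}

\subsection{Proof of the main theorem and examples}\label{ssec:end}
By Theorems \ref{thm:GL} and \ref{thm:slope}, we may replace $\slp(\pi)$ by $\slp(\phi_\pi)$ throughout Sections \ref{sec:level} and \ref{sec:char}. Take $\fe=\fc$. Parts (1) and (3) of Theorem \ref{thm:main} are then Theorem \ref{thm:level} (1) and (2), and part (2) is Theorem \ref{thm:char} (2). Corollary \ref{cor:main} is Theorem \ref{thm:level} (3) with $Y_0=0$, since $\vol(K)\vol(\fl^\vee)=1$. \qed

\smallskip
We close with two applications of Corollary \ref{cor:main} to the Swan conductor $\Sw(\phi_\pi)$. In both, $E=F$.

\begin{ex}
Let $\Lambda=\{X\in\fg\mid\val(X_{ij})\geq m_{ij}\}$, with integers $m_{ij}$, be topologically nilpotent and closed under multiplication. Suppose that it is $*$-stable if $J$ is classical. Put $K=(1+\Lambda)\cap J$. The elements of $\Lambda^\perp$ satisfy $\val(Y_{ji})\geq1-m_{ij}$, and we have $m_{ii}\geq1$. Expanding the principal minors of $Y$, we find that
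\[
\pi^K\neq0\quad\Longrightarrow\quad\Sw(\phi_\pi)\leq\max_{w\in\mathfrak S_N}\sum_{i=1}^N(m_{i,w(i)}-1).
\]
\end{ex}

\begin{ex}
Let $K$ be the principal congruence subgroup of level $\mathfrak p^{m+1}$ in $\Sp_{2n}(\mathcal O)$. Then $\fl^\vee=\mathfrak p^{-m}\mathfrak{sp}_{2n}(\mathcal O)$. So the slopes at level $K$ are distributed like the numbers $\max\{0,m-\val(y_i)\}$, where the $y_i$ are the eigenvalues of a random element of $\mathfrak{sp}_{2n}(\mathcal O)$. In particular, for $0\leq k<m$, the probability that $\Sw(\phi_\pi)=2nm-k$ equals the probability that a random symmetric $2n\times2n$ matrix over $\mathcal O$ has determinant of valuation $k$. This holds for every $n$, even when $p=3$.
\end{ex}

\begin{thebibliography}{99}
\bibitem{Art} J. Arthur, \textit{The endoscopic classification of representations: orthogonal and symplectic groups}, Amer. Math. Soc. Colloq. Publ. 61, 2013.
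\bibitem{AKY} H. Atobe, S. Kondo and S. Yasuda, \textit{Local newforms for the general linear groups over a non-archimedean local field}, Forum Math. Pi 10 (2022).
\bibitem{ABPS} A.-M. Aubert, P. Baum, R. Plymen and M. Solleveld, \textit{The local Langlands correspondence for inner forms of $\mathrm{SL}_n$}, Res. Math. Sci. 3 (2016).
\bibitem{Ber} J. Bernstein, \textit{Le ``centre'' de Bernstein} (r\'edig\'e par P. Deligne), in Repr\'esentations des groupes r\'eductifs sur un corps local, Hermann, 1984.
\bibitem{BKV} R. Bezrukavnikov, D. Kazhdan and Y. Varshavsky, \textit{On the depth $r$ Bernstein projector}, Selecta Math. 22 (2016).
\bibitem{BHS} C. Blondel, G. Henniart and S. Stevens, \textit{Jordan blocks of cuspidal representations of symplectic groups}, Algebra Number Theory 12 (2018).
\bibitem{BH} M. Bridson and A. Haefliger, \textit{Metric spaces of non-positive curvature}, Springer, 1999.
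\bibitem{BT} F. Bruhat and J. Tits, \textit{Sch\'emas en groupes et immeubles des groupes classiques sur un corps local, I, II}, Bull. Soc. Math. France 112 (1984) and 115 (1987).
\bibitem{BK} C. Bushnell and P. Kutzko, \textit{The admissible dual of $\GL(N)$ via compact open subgroups}, Ann. of Math. Stud. 129, 1993.
\bibitem{CF} S. Cotner and T. Feng, \textit{Local Langlands functoriality for Yu's supercuspidals II: Fargues--Scholze's parametrization}, arXiv:2609.16387.
\bibitem{GV} R. Ganapathy and S. Varma, \textit{On the local Langlands correspondence for split classical groups over local function fields}, J. Inst. Math. Jussieu 16 (2017).
\bibitem{GR} B. Gross and M. Reeder, \textit{Arithmetic invariants of discrete Langlands parameters}, Duke Math. J. 154 (2010).
\bibitem{HC} Harish-Chandra, \textit{Admissible invariant distributions on reductive $p$-adic groups}, Univ. Lecture Ser. 16, Amer. Math. Soc., 1999.
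\bibitem{KV} D. Kazhdan and Y. Varshavsky, \textit{On endoscopic transfer of Deligne--Lusztig functions}, arXiv:0902.3426.
\bibitem{KM} J.-L. Kim and F. Murnaghan, \textit{Character expansions and unrefined minimal $K$-types}, Amer. J. Math. 125 (2003).
\bibitem{KSV} Y. Kim, L. Spice and S. Varma, \textit{The Bernstein projector determined by a weak associate class of good cosets}, arXiv:2007.02396.
\bibitem{Kut} P. Kutzko, \textit{Towards a classification of the supercuspidal representations of $\GL_N$}, J. London Math. Soc. 37 (1988).
\bibitem{Lem} B. Lemaire, \textit{Comparison of lattice filtrations and Moy--Prasad filtrations for classical groups}, J. Lie Theory 19 (2009).
\bibitem{MS} R. Meyer and M. Solleveld, \textit{Resolutions for representations of reductive $p$-adic groups via their buildings}, J. Reine Angew. Math. 647 (2010).
\bibitem{MR} C. M\oe glin and D. Renard, \textit{Sur les paquets d'Arthur des groupes classiques et unitaires non quasi-d\'eploy\'es}, arXiv:1803.07662.
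\bibitem{Mok} C. P. Mok, \textit{Endoscopic classification of representations of quasi-split unitary groups}, Mem. Amer. Math. Soc. 235 (2015).
\bibitem{Oi} M. Oi, \textit{Depth preserving property of the local Langlands correspondence for quasi-split classical groups in a large residual characteristic}, Manuscripta Math. (2023). Numbering refers to the arXiv version of April 2018.
\bibitem{SS} P. Schneider and U. Stuhler, \textit{Representation theory and sheaves on the Bruhat--Tits building}, Publ. Math. IH\'ES 85 (1997).
\bibitem{W08} J.-L. Waldspurger, \textit{L'endoscopie tordue n'est pas si tordue}, Mem. Amer. Math. Soc. 194 (2008).
\bibitem{W10} J.-L. Waldspurger, \textit{Les facteurs de transfert pour les groupes classiques: un formulaire}, Manuscripta Math. 133 (2010).
\bibitem{W14} J.-L. Waldspurger, \textit{Stabilisation de la formule des traces tordue I: endoscopie tordue sur un corps local}, arXiv:1401.4569.
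\end{thebibliography}

\end{document}
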